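\documentclass[12pt]{article}
\usepackage[round,authoryear]{natbib}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\calU{\mathcal{U}}
\def\tr{\operatorname{tr}}
\def\Sym{\operatorname{Sym}}
\def\mat{\operatorname{mat}}
\def\eps{\varepsilon}
\def\hh{\widehat{h}}

\begin{document}
\title{Approximating the Best Separable State up to a Fixed Power in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The best separable state problem asks for the largest value $h(M)$ that an operator $0\preceq M\preceq I$ on $(\C^d)^{\otimes k}$ takes on unit product vectors. Most algorithms for it control the additive error, which says little when $h(M)$ is polynomially small, as it is for highly entangled states and noisy channels. The published multiplicative guarantees lose a fixed power of the dimension. We show that this loss can be traded for a fixed power of the optimum itself. For every fixed $k$ and $\eps>0$, we give a deterministic polynomial-time algorithm whose output $\hh$ satisfies $C^{-1}d^{-\eps}h(M)\le\hh\le h(M)^{3/8}$, with no further assumption on $M$. The exponent $3/8$ cannot be raised above $1/2$ unless spiked tensors can be detected below their conjectured computational threshold. The algorithm is a power iteration on growing tensor powers of $M$, and its analysis uses the recent theorem that $h$ is multiplicative on conjugate pairs. It follows that the geometric measure of entanglement and the minimum output min-entropy of a quantum channel can be approximated in polynomial time within a factor $8/3$, up to an additive error $\eps\log d+O(1)$.
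\end{abstract}

\section{Introduction}
\label{sec:intro}

Maximizing a quadratic form over product vectors is a basic problem in quantum information and in multilinear algebra. For a positive semidefinite operator $M$ on $(\C^d)^{\otimes k}$, the goal is to compute
\[
h(M)=\max_{\|x_1\|=\cdots=\|x_k\|=1}\langle x_1\otimes\cdots\otimes x_k,\,M(x_1\otimes\cdots\otimes x_k)\rangle .
\]
When $M\preceq I$, this is the largest probability with which $k$ unentangled parties can pass the test $M$, and computing it is known as the best separable state problem. The spectral norm of a tensor, the geometric measure of entanglement and the minimum output min-entropy of a channel are all instances of it. See, e.g., \citet{wg03} and \citet{hm13}.

In many of these instances the quantity of interest is the entropy $-\log h(M)$, which is typically of order $\log d$. The value $h(M)$ is then polynomially small, and one would like to know its exponent. The natural question is whether, for fixed $a>0$ and a sufficiently large constant multiple $b$ of $a$, one can distinguish
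\begin{equation}
\label{eq:promise}
h(M)\ge d^{-a}\qquad\text{from}\qquad h(M)\le d^{-b}
\end{equation}
in polynomial time. We know of no published algorithm that does so for any $0<a<b<1$, even when $k=2$.

Computing $h(M)$ accurately is NP-hard \citep{gurvits03}, and most work on approximation concerns additive error. \citet{bks17} distinguish $h(M)=1$ from $h(M)\le1-\delta$ in time $\exp(\widetilde O(\sqrt d))$ for $k=2$ and fixed $\delta$. \citet{ahr26} simplify and sharpen this result, again assuming perfect completeness. \citet{jwx26} obtain subexponential time without that assumption. Faster additive algorithms exist for one-way LOCC measurements \citep{bcy11} and for operators of bounded Frobenius norm \citep{malavolta26}. None of these runs in polynomial time at the accuracy $d^{-a}$ that (\ref{eq:promise}) requires. On the multiplicative side, general methods for optimization over spheres approximate $h(M)$ within a factor of about $d^{k-1}$ \citep[e.g.,][]{so11,bgglt17}. \citet{ht26} recently improved the exponent for the related $2\to q$ norm, but their ratio is still a fixed power of $d$.

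We answer the question affirmatively: problem (\ref{eq:promise}) can be solved in deterministic polynomial time whenever $b>8a/3$, for any fixed number of parties. The algorithm builds a sequence of tensors of growing order. Each step places copies of the current tensor on the lines of a grid, applies $M$ at every point of the grid, and restores positivity by repeated unfolding. If $h(M)$ is large, then in some step the application of $M$ cannot shrink the norm by much. If $h(M)$ is small, then it shrinks the norm substantially in every step. The second fact rests on a theorem of \citet{gyz26} on tensor products of conjugate pairs, which is the only deep result that we quote.

The factor $8/3$ may not be the best possible. Under the usual conjecture for the spiked tensor model, the best factor is at least $2$, and we leave the gap open. The degree of the polynomial in the running time is also very large, so the result is theoretical.

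Section~\ref{sec:meth} describes the algorithm and states its guarantees. Section~\ref{sec:app} applies them to entanglement and output entropies, and Section~\ref{sec:dis} lists open questions. The theorems are proved in Section~\ref{sec:proof}, using four lemmas proved in the Appendix.

\section{Methodology}
\label{sec:meth}

Throughout, $\|\cdot\|$ is the Euclidean norm of a vector or of the entries of a tensor, $\overline P$ is the entrywise conjugate of $P$, and $[L]=\{1,\ldots,L\}$. For a real tensor $T$ of order $N$, we write $T(x)=\langle T,x^{\otimes N}\rangle$.

\subsection{From one copy to many copies}

The definition of $h$ makes sense for any number of parties and any local dimensions, including dimension one. In a tensor product of multipartite operators, each party holds its own registers from all the factors, and may entangle them. Because of this freedom, $h(M^{\otimes n})$ can be much larger than $h(M)^n$. The excess is controlled by
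\[
\beta(P)=h(P\otimes\overline P)^{1/2}.
\]
Theorem~1 of \citet{gyz26} states that, for positive semidefinite operators $P,P_1,\ldots,P_n$ shared by the same parties, with arbitrary finite local dimensions,
\begin{equation}
\label{eq:gyz}
h\Bigl(\bigotimes_{i=1}^nP_i\Bigr)\le\beta\Bigl(\bigotimes_{i=1}^nP_i\Bigr)=\prod_{i=1}^n\beta(P_i),
\qquad\text{and}\qquad\beta(P)^2\le h(P^2).
\end{equation}
They report that Nilsson proved the multiplicativity of $\beta$ independently. With a single party, $h$ and $\beta$ both equal the operator norm and (\ref{eq:gyz}) is trivial.

By (\ref{eq:gyz}), a product vector on which $M^{\otimes n}$ is large gives a lower bound on $h(M)$. We shall compute such a vector for a value of $n$ that does not depend on $d$.

\subsection{Estimating the separable value}

The algorithm alternates between two operations. The first turns an arbitrary tensor into one that defines a norm. The second applies $M$ to many copies of the result.

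\subsubsection{Tensor unfolding}

Let $T\in(\R^p)^{\otimes N}$ with $N$ even. Grouping the first $N/2$ indices and the last $N/2$ indices gives a square matrix $\mat(T)$. We call $\Theta$ a \emph{pseudo-moment tensor} if it is symmetric under all permutations of its indices and $\mat(\Theta)\succeq0$. Such tensors are the feasible points of sum-of-squares relaxations \citep[see, e.g.,][]{bks17}. An example is $G=\E\,g^{\otimes N}$, where $g\sim N(0,I_p)$. By Lemma~\ref{le:holder}, every pseudo-moment tensor of order $N$ defines a seminorm
\[
|x|_\Theta=\Theta(x)^{1/N}.
\]

Let $\Sym$ denote averaging over all permutations of the indices. For symmetric $T$, let $[T]_+$ be the tensor obtained by setting the negative eigenvalues of $\mat(T)$ to zero. Given any $T$, we alternate these two projections, as in \citet{cg59}:
\[
T^{[0]}=\Sym T,\qquad T^{[m+1]}=\Sym\,[T^{[m]}]_+ .
\]
We stop after $m_*=\lceil\|G\|^2\rceil$ rounds and put
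\[
\calU(T)=T^{[m_*]}+G/\|G\|.
\]

\begin{thm}
\label{th:unfold}
Let $N$ be even and let $T\in(\R^p)^{\otimes N}$ satisfy $\|T\|\le1$. Then $\calU(T)$ is a pseudo-moment tensor, $\|\calU(T)\|\le2$, and
\[
T(x)\le\calU(T)(x)\qquad\text{for all }x\in\R^p.
\]
The number of rounds satisfies $m_*\le N^Np^{N/2}$.
\end{thm}

In other words, every form is dominated by a power of a computable seminorm, at almost no cost in the Euclidean norm of its coefficients.

\subsubsection{Power iteration}

Let $\Theta\in(\R^d)^{\otimes L}$. Take one copy of $(\R^d)^{\otimes k}$ for each point of the grid $[L]^k$. A \emph{line in direction $j$} is a set of $L$ points that differ only in their $j$th coordinate. For each $j$ and each line in direction $j$, place a copy of $\Theta$ on the $j$th tensor factors at the $L$ points of the line. Every factor is used exactly once, and we denote the tensor product of all these copies by $\Omega(\Theta)$. When $k=2$, one party holds a copy of $\Theta$ on each row of a square array, and the other party holds a copy on each column.

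Now let $M\succeq0$ be nonzero, and let $B=(M+\overline M)/2$ be its real part. We start from the identity matrix scaled to unit norm, $\Theta_0=I_d/\sqrt d$, which has order $L_0=2$. Given $\Theta_i$ of order $L=L_i$, put $n=L^k$ and $N=L_{i+1}=kn$, and proceed as follows.
\begin{itemize}
\item Compute
\[
F_i=B^{\otimes n}\,\Omega(\Theta_i),\qquad r_i=\max\bigl\{\|F_i\|^{1/n},\ d^{-k}\tr M\bigr\}.
\]
\item View $\R^{kd}$ as $k$ blocks of size $d$. Pad $F_i/(2r_i^n)$ and $\Theta_i^{\otimes N/L}/2$ with zeros and add them, to obtain $T_i\in(\R^{kd})^{\otimes N}$ with
\[
T_i(y_1,\ldots,y_k)=\frac{\langle F_i,(y_1\otimes\cdots\otimes y_k)^{\otimes n}\rangle}{2r_i^n}+\frac{\Theta_i(y_1)^{N/L}}2 .
\]
\item Let $U_{ij}\in(\R^d)^{\otimes N}$ be the restriction of all indices of $\calU(T_i)$ to block $j$, and set
\[
\Theta_{i+1}=\frac1{2k}\sum_{j=1}^kU_{ij}.
\]
\end{itemize}
After $J$ iterations we return $\hh(M)=\max\{r_0,\ldots,r_{J-1}\}$. Our main result is that a number of iterations independent of $d$ suffices.

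\begin{thm}
\label{th:main}
Fix $k\ge2$ and $\eps>0$, and let $q=\lceil k/(4\eps)\rceil$ and $J=16k^3q(q+1)^{4k}$. There is a constant $C$, depending only on $k$ and $\eps$, such that for every $d$ and every nonzero $M\succeq0$ on $(\C^d)^{\otimes k}$,
\begin{equation}
\label{eq:main}
C^{-1}d^{-\eps}\,h(M)\le\hh(M)\le\bigl\{h(M^2)\,\beta(M^2)\bigr\}^{1/4}.
\end{equation}
In particular, if $M\preceq I$, then
\begin{equation}
\label{eq:power}
C^{-1}d^{-\eps}\,h(M)\le\hh(M)\le h(M)^{3/8}.
\end{equation}
The value $\hh(M)$ can be computed to any fixed relative accuracy in deterministic polynomial time.
\end{thm}

Taking $\eps<3b/8-a$ in (\ref{eq:power}) solves problem (\ref{eq:promise}) for all large $d$ whenever $b>8a/3$. The exponent does not depend on the number of parties. If $M\preceq I$ and $\beta(M)=h(M)$, then (\ref{eq:main}) gives the better bound $\hh(M)\le h(M)^{1/2}$. This is the case for separable measurements \citep{hm13} and, by (\ref{eq:gyz}), for conjugate pairs.

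Under standard assumptions, neither loss in (\ref{eq:power}) can be removed entirely. Consider first the factor $d^{-\eps}$. A polynomial-time algorithm that distinguishes $h(M)=1$ from $h(M)\le1/2$ would contradict the exponential time hypothesis \citep{hm13}. By (\ref{eq:gyz}), a fixed tensor power lowers $1/2$ to any positive constant. Hence $d^{-\eps}$ cannot be replaced by a constant under that hypothesis.

For the exponent, consider the spiked tensor $\lambda\,u\otimes v\otimes w+d^{-1/2}E$ of \citet{rm14}. Here $u,v,w\in\R^d$ are unit vectors, $E$ has independent standard normal entries, and $\lambda\le d^{1/4}$. Let $A$ be the $d\times d^2$ unfolding of this tensor, and let $M=A^\top A/(9d)$. With high probability $M\preceq I$. Moreover, $h(M)=O(1/d)$ when $\lambda=0$ \citep[see, e.g.,][]{ts14}, whereas $h(M)\ge\lambda^2/(10d)$ when $\lambda\ge1$. If (\ref{eq:power}) held for every $\eps$ with some exponent $\alpha>1/2$ in place of $3/8$, the spike could be detected at $\lambda=d^{1/4-\delta}$ for some $\delta>0$. This is conjectured to be impossible in polynomial time; see \citet{hkprss17} for evidence.

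\section{Application to Entanglement and Output Entropies}
\label{sec:app}

The geometric measure of entanglement of a density operator $\rho$ on $(\C^d)^{\otimes k}$ is $G(\rho)=-\log h(\rho)$. For pure states this is the logarithmic form of the measure of \citet{wg03}.

Next, let $\mathcal N$ be a quantum channel given by an isometry $V$ into $\C^d\otimes\C^d$, followed by the partial trace over the second factor. Its minimum output min-entropy is
\[
H_\infty(\mathcal N)=-\log\max_\rho\lambda_{\max}(\mathcal N(\rho))=-\log h(VV^*).
\]
See, e.g., \citet{hm13}. Both $\rho$ and $VV^*$ lie between $0$ and $I$, so taking logarithms in (\ref{eq:power}) gives the following.

\begin{cor}
\label{co:entropy}
Fix $k\ge2$ and $\eps>0$, and let $H$ be either $G(\rho)$ or $H_\infty(\mathcal N)$. In deterministic polynomial time one can compute a number $\widehat H$ such that
\[
\frac38H\le\widehat H\le H+\eps\log d+O(1).
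\]
\end{cor}

For any fixed $\delta>0$, both quantities can therefore be approximated within a factor $8/3+\delta$ on instances with $H\ge\delta\log d$ and $d$ large. The R\'enyi entropies of order $p>1$ satisfy $H_\infty\le H_p\le\frac p{p-1}H_\infty$. Corollary~\ref{co:entropy} thus extends to the minimum output R\'enyi entropy of order $p$, with $3(p-1)/(8p)$ in place of $3/8$.

For real inputs, the regularized quantities admit a better factor. Let $0\preceq M\preceq I$ be real and nonzero. By (\ref{eq:gyz}),
\[
H^{\rm reg}:=-\lim_{n\to\infty}\frac1n\log h(M^{\otimes n})=-\log\beta(M),
\]
and $h(M\otimes M)=\beta(M\otimes M)=\beta(M)^2$. Applying (\ref{eq:main}) to $M\otimes M$ yields
\[
\frac12H^{\rm reg}\le-\frac12\log\hh(M\otimes M)\le H^{\rm reg}+\eps\log d+O(1).
\]

\section{Conclusions}
\label{sec:dis}

Up to a factor $d^{\eps}$, the separable value of an arbitrary measurement is polynomially related to a quantity that can be computed in polynomial time. Several questions remain. The best exponent in (\ref{eq:power}) is at least $3/8$ and conjecturally at most $1/2$. Our algorithm estimates $h(M)$ but does not produce a good product vector for a single copy of $M$, because it relies on (\ref{eq:gyz}) only as an inequality. Finally, for fixed $k$ the order $L_J$ is doubly exponential in a power of $1/\eps$, and we have made no attempt to reduce it.

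\section{Proofs}
\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{th:unfold}]
For any tensor $S$ of order $N$, the value $S(x)$ is the quadratic form of $\mat(S)$ at $x^{\otimes N/2}$. It is unchanged by $\Sym$ and cannot decrease under $[\,\cdot\,]_+$. Since $G(x)\ge0$, we get $T(x)\le\calU(T)(x)$.

Let $\delta_m=\|T^{[m]}-[T^{[m]}]_+\|$. This is the distance from $T^{[m]}$ to the cone of tensors with positive semidefinite unfolding. Because $\Sym$ is an orthogonal projection,
\[
\|T^{[m+1]}\|^2\le\|[T^{[m]}]_+\|^2=\|T^{[m]}\|^2-\delta_m^2 .
\]
Hence $\|\calU(T)\|\le2$ and $\sum_m\delta_m^2\le1$. Also, $T^{[m+1]}$ is the symmetric tensor closest to $[T^{[m]}]_+$, so
\[
\delta_{m+1}\le\|T^{[m+1]}-[T^{[m]}]_+\|\le\delta_m .
\]
It follows that $\delta_{m_*}\le m_*^{-1/2}\le1/\|G\|$. All eigenvalues of $\mat(T^{[m_*]})$ are therefore at least $-1/\|G\|$.

The tensor $\calU(T)$ is symmetric, so it suffices to check that its unfolding is nonnegative on symmetric tensors $S$ of order $N/2$. Keeping only the Hermite component of top degree gives
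\[
\langle S,\mat(G)S\rangle=\E\,S(g)^2\ge(N/2)!\,\|S\|^2\ge\|S\|^2 .
\]
Together with the eigenvalue bound, this proves $\mat(\calU(T))\succeq0$.

By Wick's formula, $G$ is a sum of at most $N^{N/2}$ tensors of norm $p^{N/4}$. This gives the bound on $m_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We first check by induction that each $\Theta_i$ is a pseudo-moment tensor with $\|\Theta_i\|\le1$. This is clear for $i=0$. If it holds for $i$, then $\|T_i\|\le1$, so Theorem~\ref{th:unfold} applies to $T_i$. Each $U_{ij}$ is symmetric and has norm at most $2$, and its unfolding is a principal submatrix of $\mat(\calU(T_i))$. The claim follows for $i+1$.

\medskip
\emph{Upper bound.} The operator $B^{\otimes n}$ is the average of the operators $\bigotimes_{a\in[L]^k}M_a$ over all choices $M_a\in\{M,\overline M\}$. Both $h$ and $\beta$ are invariant under conjugation. For each choice, Lemma~\ref{le:upper} therefore gives
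\[
\Bigl\|\Bigl(\bigotimes_aM_a\Bigr)\Omega(\Theta_i)\Bigr\|^2
=\Bigl\langle\Omega(\Theta_i),\Bigl(\bigotimes_aM_a^2\Bigr)\Omega(\Theta_i)\Bigr\rangle
\le\bigl\{h(M^2)\beta(M^2)\bigr\}^{n/2}.
\]
Thus $\|F_i\|^{1/n}\le\{h(M^2)\beta(M^2)\}^{1/4}$. The other term in $r_i$ obeys the same bound, because
\[
d^{-k}\tr M\le h(M)\le h(M^2)^{1/2}\qquad\text{and}\qquad h(M^2)\le\beta(M^2).
\]
This proves the upper bound in (\ref{eq:main}). If $M\preceq I$, then $h(M^2)\le h(M)$, and $\beta(M^2)\le h(M^4)^{1/2}\le h(M)^{1/2}$ by (\ref{eq:gyz}). This gives the upper bound in (\ref{eq:power}).

\medskip
\emph{Lower bound.} Write $|\cdot|_i$ for the seminorm of $\Theta_i$. We have $U_{ij}(y)\le2k\,\Theta_{i+1}(y)$ for every $y$. Theorem~\ref{th:unfold} and the triangle inequality for the seminorm of $\calU(T_i)$ then give
\begin{equation}
\label{eq:dominate}
T_i(y_1,\ldots,y_k)\le\Bigl(\sum_{j=1}^kU_{ij}(y_j)^{1/N}\Bigr)^N\le2k\Bigl(\sum_{j=1}^k|y_j|_{i+1}\Bigr)^N .
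\end{equation}
We draw two consequences, using $4k\le2^N$ in each.

First, setting $y_2=\cdots=y_k=0$ in (\ref{eq:dominate}) shows that
\begin{equation}
\label{eq:nested}
|y|_i\le2\,|y|_{i+1}\qquad\text{for all }y\in\R^d .
\end{equation}
Since $|y|_0=d^{-1/4}\|y\|$, every $|\cdot|_i$ is a norm. Let $|\cdot|_i^*$ be its dual norm.

Second, let $w=w_1\otimes\cdots\otimes w_k$ and $y=y_1\otimes\cdots\otimes y_k$, where $|w_j|_i^*=|y_j|_{i+1}=1$ for all $j$. Apply Lemma~\ref{le:lower} to $Y=By$, and then use (\ref{eq:dominate}):
\[
|\langle w,By\rangle|^n\le\langle\Omega(\Theta_i),(By)^{\otimes n}\rangle=\langle F_i,y^{\otimes n}\rangle
\le2r_i^n\,T_i(y_1,\ldots,y_k)\le r_i^n(2k)^{N}.
\]
As $N=kn$, homogeneity gives, for all $w_j,y_j\in\R^d$,
\begin{equation}
\label{eq:step}
|\langle w,By\rangle|\le(2k)^k\,r_i\prod_{j=1}^k|w_j|_i^*\,|y_j|_{i+1}.
\end{equation}

Now rescale the norms by setting $\nu_i(y)=2^id^{1/4}|y|_i$. By (\ref{eq:nested}) and $\|\Theta_J\|\le1$,
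\[
\|y\|=\nu_0(y)\le\nu_1(y)\le\cdots\le\nu_J(y)\le2^Jd^{1/4}\|y\|.
\]
Moreover, $\nu_i^*(w_j)\,\nu_{i+1}(y_j)=2\,|w_j|_i^*\,|y_j|_{i+1}$. By (\ref{eq:step}), the hypotheses of Lemma~\ref{le:peel} hold with $R=k^k\,\hh(M)$ and $\Lambda=2^Jd^{1/4}$. Let $h_\R$ be the maximum of $\langle x,Bx\rangle$ over real unit product vectors $x$. The lemma gives
\[
h_\R\le2(q+1)^{2k}(4k)^k\,2^{Jk/q}\,d^{k/(4q)}\,\hh(M),
\]
and $k/(4q)\le\eps$.

It remains to compare $h_\R$ with $h(M)$. For real $x$ we have $\|M^{1/2}x\|^2=\langle x,Bx\rangle$. The norms of the real and imaginary parts of a complex unit vector sum to at most $\sqrt2$. Splitting each factor of a complex unit product vector $x$ in this way gives $\|M^{1/2}x\|\le2^{k/2}h_\R^{1/2}$. Hence $h(M)\le2^kh_\R$, and the lower bound follows.

\medskip
\emph{Running time.} The orders $L_0,\ldots,L_J$ depend only on $k$ and $\eps$. All tensors therefore have $d^{O(1)}$ entries, and each call to $\calU$ takes $d^{O(1)}$ rounds by Theorem~\ref{th:unfold}. Since $\hh(tM)=t\,\hh(M)$ for $t>0$, we may assume $\tr M=1$, so that $r_i\ge d^{-k}$. The maps from $\Theta_i$ to $r_i$ and $T_i$ then have Lipschitz constants $d^{O(1)}$ on bounded sets. The two projections in $\calU$ are nonexpansive, so rounding errors within $\calU$ only add up. As $J$ is constant, it suffices to carry out each operation to accuracy $d^{-O(1)}$.
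\end{proof}

\appendix
\section{Auxiliary Results}

The first lemma is a form of the standard H\"older inequality for pseudo-moments.

\begin{lem}
\label{le:holder}
Let $\Theta$ be a pseudo-moment tensor of even order $L$ on $\R^p$.
\begin{itemize}
\item[(a)] The function $|\cdot|_\Theta$ is a seminorm, and $|\langle\Theta,u^{\otimes(L-1)}\otimes v\rangle|\le|u|_\Theta^{L-1}|v|_\Theta$ for all $u,v$.
\item[(b)] Suppose that $|\cdot|_\Theta$ is a norm and that $|w|_\Theta^*=1$. Then for every $Y\in(\R^p)^{\otimes m}$,
\[
\langle Y,w^{\otimes m}\rangle^L\le\langle\Theta^{\otimes m},Y^{\otimes L}\rangle,
\]
where the $s$th copy of $\Theta$ is contracted with the $s$th indices of the $L$ copies of $Y$.
\end{itemize}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{le:holder}]
(a) Define a linear functional on binary forms of degree $L$ by
\[
\ell(s^at^{L-a})=\langle\Theta,u^{\otimes a}\otimes v^{\otimes(L-a)}\rangle .
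\]
If $f=\sum_af_as^at^{L/2-a}$, then $\ell(f^2)$ is the quadratic form of $\mat(\Theta)$ at $\sum_af_au^{\otimes a}\otimes v^{\otimes(L/2-a)}$, and is therefore nonnegative. Every nonnegative binary form is a sum of squares, so $\ell$ preserves inequalities between forms. Apply it to Young's inequality
\[
\pm s^{L-1}t\le\frac{L-1}L\,\alpha s^L+\frac1L\,\alpha^{1-L}t^L,
\]
and take the infimum over $\alpha>0$. This gives the stated bound. The bound in turn yields $|u+v|_\Theta^L\le|u+v|_\Theta^{L-1}(|u|_\Theta+|v|_\Theta)$, and hence the triangle inequality.

(b) Let $u$ maximize $\langle w,u\rangle$ subject to $\Theta(u)=1$. The maximum is $1$, so the Lagrange condition reads $\langle w,v\rangle=\langle\Theta,u^{\otimes(L-1)}\otimes v\rangle$ for all $v$. Regard $\Xi=\Theta^{\otimes m}$ as a tensor of order $L$ on $(\R^p)^{\otimes m}$. It is symmetric and its unfolding is a Kronecker power of $\mat(\Theta)$, so it is a pseudo-moment tensor. The vector $U=u^{\otimes m}$ satisfies $|U|_\Xi=1$ and $\langle\Xi,U^{\otimes(L-1)}\otimes Y\rangle=\langle Y,w^{\otimes m}\rangle$. Now apply (a) to $\Xi$.
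\end{proof}

The next lemma repeats this inequality once in each direction, as in the usual argument for box norms \citep[see, e.g.,][]{gowers07}.

\begin{lem}
\label{le:lower}
Let $\Theta$ be a pseudo-moment tensor of even order $L$ on $\R^d$ such that $|\cdot|_\Theta$ is a norm. Let $k\ge1$ and $|w_1|_\Theta^*=\cdots=|w_k|_\Theta^*=1$. Then for every $Y\in(\R^d)^{\otimes k}$,
\[
|\langle Y,w_1\otimes\cdots\otimes w_k\rangle|^{L^k}\le\langle\Omega(\Theta),Y^{\otimes L^k}\rangle .
\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{le:lower}]
Write $\Omega_k$ for $\Omega(\Theta)$ on the grid $[L]^k$, and use induction on $k$. For $k=1$, the claim follows from the definition of the dual norm.

For $k\ge2$, put $m=L^{k-1}$ and cut the grid into $L$ layers according to the last coordinate. Each layer carries a copy of $\Omega_{k-1}$, and each of the $m$ lines in direction $k$ carries a copy of $\Theta$. Let $Y'\in(\R^d)^{\otimes m}$ be the contraction of $Y^{\otimes m}$ with $\Omega_{k-1}$, which leaves the last index of each copy of $Y$ free. Let $Y''$ be the contraction of the last index of $Y$ with $w_k$. By Lemma~\ref{le:holder}(b),
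\[
\langle\Omega_k,Y^{\otimes L^k}\rangle=\langle\Theta^{\otimes m},(Y')^{\otimes L}\rangle
\ge\langle Y',w_k^{\otimes m}\rangle^L=\langle\Omega_{k-1},(Y'')^{\otimes m}\rangle^L .
\]
The induction hypothesis for $Y''$ completes the proof.
\end{proof}

A direct application of (\ref{eq:gyz}) would bound the left side of the next lemma by $\prod_a\beta(P_a)$, which leads to the exponent $1/4$ in (\ref{eq:power}). Giving each party its own direction improves this.

\begin{lem}
\label{le:upper}
Let $\Theta\in(\R^d)^{\otimes L}$ satisfy $\|\Theta\|\le1$, and let $P_a$, $a\in[L]^k$, be positive semidefinite operators on $(\C^d)^{\otimes k}$. Then
\[
\Bigl\langle\Omega(\Theta),\Bigl(\bigotimes_aP_a\Bigr)\Omega(\Theta)\Bigr\rangle\le\prod_a\bigl\{h(P_a)\,\beta(P_a)\bigr\}^{1/2}.
\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{le:upper}]
We first reduce the grid $[L]^k$ to the cube $\{0,1\}^k$, and then bound the cube.

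\medskip
\emph{Reduction to the cube.} An \emph{$m$-colored operator} is a positive semidefinite operator on finitely many registers $\C^d$, each of which has a color in $[m]$. A $0$-colored operator is a nonnegative number. Let $Q$ be $m$-colored. For each register of color $m$, choose a unit vector on that register and its twin in $\overline Q$, and let $X$ be the tensor product of these vectors. The partial inner product
\[
Q_X=\langle X|\,Q\otimes\overline Q\,|X\rangle
\]
acts on the remaining registers of both factors, and is $(m-1)$-colored. Define
\[
\kappa_0(Q)=Q,\qquad\kappa_m(Q)=\sup_X\kappa_{m-1}(Q_X)^{1/2}.
\]

Let $Q_a$, $a\in[L]^m$, be $m$-colored operators with the same list of registers and colors. For each register $\rho$ of color $j$ and each line in direction $j$, place a vector of norm at most one on the $L$ copies of $\rho$ along the line. Let $\Omega$ be the tensor product of all these vectors. We claim that
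\begin{equation}
\label{eq:reduce}
\Bigl\langle\Omega,\Bigl(\bigotimes_aQ_a\Bigr)\Omega\Bigr\rangle\le\prod_a\kappa_m(Q_a).
\end{equation}

This is trivial for $m=0$. For $m\ge1$, write $a=(b,s)$ with $b\in[L]^{m-1}$ and $s\in[L]$. Then $\Omega=\Omega'\otimes\bigotimes_s\Omega_s$, where $\Omega'$ collects the vectors on lines in direction $m$, and $\Omega_s$ collects those on lines inside layer $s$. Put
\[
R_s=\langle\Omega_s|\bigotimes_bQ_{b,s}|\Omega_s\rangle .
\]
This operator is positive semidefinite. It has one register for each pair $(b,\rho)$ with $\rho$ of color $m$. Treat each such pair as a party. Then $\Omega'$ is a product vector across the parties, and (\ref{eq:gyz}) gives
\[
\Bigl\langle\Omega,\Bigl(\bigotimes_aQ_a\Bigr)\Omega\Bigr\rangle
=\Bigl\langle\Omega',\Bigl(\bigotimes_sR_s\Bigr)\Omega'\Bigr\rangle\le\prod_s\beta(R_s).
\]
Fix $s$, and take a product vector attaining $h(R_s\otimes\overline{R_s})$. It has the form $\bigotimes_bX_b$, where each $X_b$ is admissible in the definition of $\kappa_m(Q_{b,s})$. Contracting with this vector first, and then using the induction hypothesis, we get
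\[
\beta(R_s)^2=\Bigl\langle\Omega_s\otimes\overline{\Omega_s},\Bigl(\bigotimes_b(Q_{b,s})_{X_b}\Bigr)\,\Omega_s\otimes\overline{\Omega_s}\Bigr\rangle
\le\prod_b\kappa_{m-1}\bigl((Q_{b,s})_{X_b}\bigr)\le\prod_b\kappa_m(Q_{b,s})^2 .
\]
This proves (\ref{eq:reduce}).

\medskip
\emph{The cube.} Let $P\succeq0$ act on $(\C^d)^{\otimes k}$, and give its $j$th register color $j$. By (\ref{eq:reduce}), it suffices to show that $\kappa_k(P)^2\le h(P)\beta(P)$. Unrolling the definition, $\kappa_k(P)^{2^k}$ is a supremum of numbers of the form
\[
Z=\Bigl\langle\bigotimes_eX_e,\Bigl(\bigotimes_vP_v\Bigr)\bigotimes_eX_e\Bigr\rangle .
\]
Here $v$ runs over the vertices of $\{0,1\}^k$, each $P_v$ is $P$ or $\overline P$, and $e$ runs over the edges of the cube. If $e$ has direction $j$, then $X_e$ is a unit vector on the $j$th registers of its two endpoints.

Every edge has exactly one endpoint of even parity. For each even vertex $v$, let
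\[
\omega_v=\tr_v\Bigl[(P_v^{1/2}\otimes I)\Bigl(\bigotimes_{e\ni v}X_eX_e^*\Bigr)(P_v^{1/2}\otimes I)\Bigr],
\]
where $\tr_v$ is the partial trace over the registers of $v$. This is a positive semidefinite operator on the registers at the other ends of the $k$ edges. Its trace is the expectation of $P_v$ in a product of $k$ density operators, so $\tr\omega_v\le h(P)$. Moreover,
\[
Z=\tr\Bigl[\Bigl(\bigotimes_{v\text{ odd}}P_v\Bigr)\Bigl(\bigotimes_{v\text{ even}}\omega_v\Bigr)\Bigr].
\]

Now take the even vertices as the parties, and give each of them the registers on which its $\omega_v$ acts. An odd vertex has $k$ distinct neighbors, so its $k$ registers belong to $k$ distinct parties. Viewed as an operator shared by all the parties, with dimension one for the others, each odd $P_v$ therefore still has $\beta(P_v)=\beta(P)$. Expanding each $\omega_v$ in its eigenvectors and applying (\ref{eq:gyz}) once more, we obtain
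\[
Z\le\Bigl(\prod_{v\text{ even}}\tr\omega_v\Bigr)\,h\Bigl(\bigotimes_{v\text{ odd}}P_v\Bigr)\le h(P)^{2^{k-1}}\beta(P)^{2^{k-1}},
\]
as required.
\end{proof}

The last lemma converts bounds between consecutive norms into a Euclidean bound. It is a multilinear relative of the fact that a symmetric operator bounded in some norm is also bounded in the Euclidean norm \citep{lax54}. The decomposition in the proof is modeled on the real interpolation method \citep[see, e.g.,][]{bl76}.

\begin{lem}
\label{le:peel}
Let $k,q\ge1$ be integers and let $J=16k^3q(q+1)^{4k}$. Let $\nu_0,\ldots,\nu_J$ be norms on $\R^d$ with
\[
\|x\|\le\nu_0(x)\le\cdots\le\nu_J(x)\le\Lambda\|x\|\qquad\text{for all }x.
\]
Let $B$ be a positive semidefinite operator on $(\R^d)^{\otimes k}$. Suppose that for all $0\le i<J$ and all $w_j,y_j\in\R^d$,
\[
|\langle w_1\otimes\cdots\otimes w_k,\,B(y_1\otimes\cdots\otimes y_k)\rangle|\le R\prod_{j=1}^k\nu_i^*(w_j)\,\nu_{i+1}(y_j).
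\]
Then the maximum $h_\R$ of $\langle x,Bx\rangle$ over real unit product vectors satisfies
\[
h_\R\le2(q+1)^{2k}\bigl(4\Lambda^{1/q}\bigr)^kR .
\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{le:peel}]
If $p$ is the Euclidean projection of $x$ onto a closed convex set $D$, then
\begin{equation}
\label{eq:proj}
\langle x-p,v-p\rangle\le0\qquad\text{for all }v\in D.
\end{equation}
Consequently, if $p'$ is the projection of $x$ onto a closed convex subset of $D$, then
\begin{equation}
\label{eq:pyth}
\|p-p'\|^2\le\|x-p'\|^2-\|x-p\|^2 .
\end{equation}

\emph{Decomposing a unit vector.} Let $K=\Lambda^{1/q}$ and $\|x\|=1$. For $0\le\ell\le q$, let $p_{i,\ell}$ be the projection of $x$ onto the ball $\{v:\nu_i(v)\le K^\ell\}$, and let $p_{i,-1}=0$. Then $p_{i,q}=x$, so
\[
x=\sum_{\ell=0}^qz_{i,\ell}(x),\qquad\text{where}\quad z_{i,\ell}(x)=p_{i,\ell}-p_{i,\ell-1}.
\]
For $\ell\ge0$, (\ref{eq:proj}) gives
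\[
K^\ell\,\nu_i^*(x-p_{i,\ell})\le\langle x-p_{i,\ell},p_{i,\ell}\rangle\le\|p_{i,\ell}\|-\|p_{i,\ell}\|^2\le1 .
\]
The resulting bound $\nu_i^*(x-p_{i,\ell})\le K^{-\ell}$ also holds for $\ell=-1$, since $\nu_i^*(x)\le\|x\|=1$. Together with the definition of $p_{i,\ell}$ and (\ref{eq:pyth}), this shows that
\begin{equation}
\label{eq:pieces}
\nu_i^*(z_{i,\ell}(x))\le2K^{1-\ell},\qquad\nu_i(z_{i,\ell}(x))\le2K^\ell,\qquad\|z_{i,\ell}(x)\|\le1 .
\end{equation}

\emph{Choosing the step.} Let $x_1,\ldots,x_k$ be unit vectors whose tensor product attains $h_\R$. For fixed $\ell$, the balls shrink as $i$ grows. By (\ref{eq:pyth}), the projections of each $x_j$ satisfy
\[
\sum_{i=0}^{J-1}\|p_{i,\ell}-p_{i+1,\ell}\|^2\le1 .
\]
Sum this over the $kq$ pairs $(j,\ell)$ with $0\le\ell<q$. There is then an index $i<J$ at which all these distances are at most
\[
\delta:=(kq/J)^{1/2}=\frac1{4k(q+1)^{2k}} .
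\]
For this $i$, we have $\|z_{i,\ell}(x_j)-z_{i+1,\ell}(x_j)\|\le2\delta$ for all $j$ and $\ell$.

\medskip
\emph{Choosing the pieces.} Expand $x_1\otimes\cdots\otimes x_k$ into $(q+1)^k$ products of the pieces $z_{i,\ell}(x_j)$. By the triangle inequality for $\|B^{1/2}\cdot\|$, there are $\ell_1,\ldots,\ell_k$ such that $w=\bigotimes_jz_{i,\ell_j}(x_j)$ satisfies
\[
\langle w,Bw\rangle\ge(q+1)^{-2k}h_\R .
\]
Let $y=\bigotimes_jz_{i+1,\ell_j}(x_j)$. Changing one factor at a time writes $w-y$ as a sum of $k$ product vectors, each of norm at most $2\delta$. For real product vectors $u$ and $v$, the Cauchy--Schwarz inequality gives $|\langle u,Bv\rangle|\le h_\R\|u\|\|v\|$. Hence
\[
\langle w,By\rangle\ge\bigl\{(q+1)^{-2k}-2k\delta\bigr\}h_\R=\tfrac12(q+1)^{-2k}h_\R .
\]
On the other hand, the hypothesis and (\ref{eq:pieces}) give
\[
\langle w,By\rangle\le R\prod_{j=1}^k\bigl(2K^{1-\ell_j}\cdot2K^{\ell_j}\bigr)=(4K)^kR .
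\]
Comparing the two bounds proves the lemma.
\end{proof}

\end{document}
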